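\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\hfill$\blacksquare$\bigbreak}
\newcommand{\claim}[2]{\par\medskip\noindent(#1) {\em #2}\par\medskip\noindent\ignorespaces}
\newcommand{\G}{\mathcal{G}}

\title{Banana trees with prescribed path lengths,\\
and the Gy\'arf\'as--Sumner conjecture for subdivided trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A banana tree is made from a tree by replacing each edge with one or more paths. Scott and Seymour proved that, for every banana tree $J$, every graph with bounded clique number and large enough chromatic number contains an induced subdivision of $J$. We show that there is an absolute constant $\ell$ such that, if the paths of $J$ have lengths divisible by $\ell$, then only edges with an end in the $2$-core of $J$ need be subdivided. When $J$ is a tree, no edge is subdivided at all. Thus the Gy\'arf\'as--Sumner conjecture holds for the tree obtained from an arbitrary tree by replacing each edge with a path of length $\ell$.
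\end{abstract}

\section{Introduction}

Graphs are finite and simple, while multigraphs may have parallel edges but no loops. We write $\chi(G)$ and $\omega(G)$ for the chromatic number and clique number of $G$. A {\em copy} of $J$ in $G$ is an induced subgraph isomorphic to $J$, and if there is one then $G$ {\em contains} $J$. A {\em subdivision} of a multigraph $H$ is a graph made by substituting internally disjoint paths of positive length for the edges of $H$.

Call $H$ {\em pervasive} if, for each subdivision $J$ of $H$, every graph with bounded clique number and large enough chromatic number contains a subdivision of $J$. The first theorem of this kind is due to Scott:

\begin{thm}\label{scott}
{\rm \cite{scott}} All trees are pervasive.
\end{thm}

Chudnovsky, Scott and Seymour~\cite{longholes} proved the same for cycles. Both results are contained in the banana tree theorem of Scott and Seymour:

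\begin{thm}\label{banana}
{\rm \cite{bananas}} Adding parallel edges to a tree always gives a pervasive multigraph.
\end{thm}

The question of which multigraphs are pervasive has since been settled. A recent paper of Walczak~\cite{walczak} proves the conjecture of~\cite{bananas} that every multigraph is ``widespread''. Together with~\cite{burling,strings}, this shows that for every $H$, a graph with bounded clique number and large chromatic number contains either a subdivision of $H$ or a large graph from Burling's construction.

None of these results says {\em which} subdivision appears. The length of a cycle cannot be prescribed, since there are graphs of large girth and large chromatic number~\cite{erdos}, although its residue can be~\cite{residue}. For a tree, Scott's proof gives a finite list of subdivisions, one of which must appear. Gy\'arf\'as~\cite{gyarfas75} and Sumner~\cite{sumner} proposed that no subdividing is needed:

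\begin{thm}\label{GS}
{\bf Conjecture:} For every tree $T$ and every $\kappa$, the graphs $G$ with $\omega(G)\le\kappa$ that do not contain $T$ have bounded chromatic number.
\end{thm}

This is known for subdivided stars~\cite{scott}, trees of radius two~\cite{KP}, some trees of radius three~\cite{KZ}, and some trees with just two vertices of degree more than two~\cite{distant}; see~\cite{survey} for more. To our knowledge it has not been proved for any tree with three such vertices pairwise far apart.

The {\em core} of a graph is its largest subgraph with all degrees at least two, so the core of a tree is null. We prove the following strengthening of \ref{banana}.

\begin{thm}\label{main}
Let $\ell=300!$. Let $H$ be obtained from a tree by adding parallel edges, and let $J$ be a subdivision of $H$ in which every edge becomes a path of length divisible by $\ell$. For every $\kappa$ there exists $c$ such that every graph $G$ with $\omega(G)\le\kappa$ and $\chi(G)>c$ contains a subdivision of $J$ in which only edges with an end in the core of $J$ are subdivided.
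\end{thm}

Every subdivision of $H$ can be subdivided further to give such a graph $J$, so \ref{main} implies \ref{banana}. When $H$ is a tree, $G$ contains $J$ itself. By lengthening the paths that end in leaves, we deduce:

\begin{thm}\label{trees}
Conjecture \ref{GS} holds for every tree in which the distance between every two vertices of degree more than two is divisible by $\ell$. In particular, every tree has a subdivision for which \ref{GS} holds.
\end{thm}

We have not tried to minimize $\ell$. One would like to replace ``divisible by $\ell$'' with ``at least $\ell$'', and to leave a whole spanning tree of $J$ unsubdivided, which is the most that large girth allows. We have not been able to prove either statement, and \ref{GS} remains open.

We use some terminology from~\cite{bananas}. Let $\chi^\rho(G)$ be the largest chromatic number of a ball of radius $\rho$ in $G$. An {\em ideal} is a class of graphs closed under taking induced subgraphs. It is {\em colourable} if $\chi$ is bounded on it, {\em $\rho$-bounded} if $\chi^\rho$ is bounded on it, and {\em $\rho$-controlled} if all its $\rho$-bounded subideals are colourable.

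Known theorems deal with $300$-controlled ideals (section 7), so most of the paper concerns graphs whose small balls have bounded chromatic number. The main work is in sections 3--5. There we build trees of any height in which consecutive branch vertices are at distance at most $300$, with enough choice that Ramsey's theorem makes all these distances equal. Section 6 attaches such trees to a banana tree, following the strategy of~\cite{bananas}.

\section{Large sets}

In sections 2--6 we fix integers $h\ge2$, $\kappa$, $\tau$ and $\rho\ge300$, and graphs $G_1,G_2,\ldots$ with
$$\omega(G_n)\le\kappa,\qquad \chi^\rho(G_n)\le\tau,\qquad \chi(G_n)\ge n.$$
To avoid a long hierarchy of constants, we work in their ultraproduct $G$. Fix a nonprincipal ultrafilter on the positive integers, and let ``almost all $n$'' refer to it. A vertex, set, path or function in $G$ means a sequence of such objects, one for each $G_n$. Constructions are carried out in each $G_n$ separately, and a statement about these objects holds in $G$ if it holds for almost all $n$. Parameters such as $k$ and $\lambda$, and the rooted graphs of the next section, do not depend on $n$. Lengths of paths, values of functions and the number of steps in a process may do so.

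We write $\chi(Z)$ for $\chi(G[Z])$. A set $Z=(Z_n)$ of vertices is {\em small} if there is an integer $c$ with $\chi(Z_n)\le c$ for almost all $n$, and {\em large} otherwise. We use the following facts freely.
\begin{itemize}
\item $V(G)$ is large. Balls of radius at most $\rho$ are small, and so is every union of finitely many small sets.
\item Every large set has a large component: take one of greatest chromatic number in each $G_n$.
\item If a property of vertices is defined in each $G_n$, and every large subset of $Z$ has a vertex with the property, then the vertices of $Z$ without it form a small set.
\end{itemize}
A set $Z$ is {\em connected} if $G[Z]$ is, and $N_Z^a[v]$ is the ball of $G[Z]$ with centre $v$ and radius $a$. Two sets or subgraphs are {\em anticomplete} if they are disjoint and no edge joins them. The next lemma records breadth-first search and the path argument of Gy\'arf\'as~\cite{gyarfas87}.

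\begin{thm}\label{basic}
Let $C$ be connected, let $x\in C$, and let $Z\subseteq C$ be large. Then
\begin{itemize}
\item some large subset of $Z$ consists of vertices all at the same $G[C]$-distance from $x$, and this distance is at least two; and
\item there are a large connected set $Z_1\subseteq Z$, a vertex $u\in Z_1$, and a path $P$ of $G[C]$ from $x$ to $u$, such that $V(P)\setminus\{u\}$ is anticomplete to $Z_1\setminus\{u\}$.
\end{itemize}
\end{thm}
\Proof For some parity, the vertices of $Z$ whose distance from $x$ has that parity form a large set. A large component of this set satisfies the first statement.

For the second, let $K$ be a large component of $Z\setminus\{x\}$, and take a shortest path of $G[C]$ from $x$ to a vertex $x'$ with a neighbour in $K$. The nonneighbours of $x'$ in $K$ have a large component $K'$. Since $K$ is connected, some $u\in K$ is adjacent to $x'$ and has a neighbour in $K'$. Extend the path to $u$, and let $Z_1=K'\cup\{u\}$.~\bbox

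\begin{thm}\label{stable}
Suppose we are given finitely many properties of large sets, each inherited by supersets, and every large subset of a large set $Z$ has at least one of them. Then for some large $Z'\subseteq Z$, one of the properties holds for all large subsets of $Z'$.
\end{thm}
\Proof Otherwise, pass to a large subset without the first property, then to a large subset of that without the second, and so on. The final set has none of the properties.~\bbox

\section{A Ramsey theorem for rooted graphs}

We begin with a rooted version of a lemma of~\cite{bananas}.

\begin{thm}\label{star}
For all $d,D\ge1$ there exists $N$ with the following property. Let $B$ be a graph with $\omega(B)\le\kappa$, let $b\in V(B)$, and let $A$ be a set of $N$ vertices at distance at most $d$ from $b$. Then $B$ has an induced subtree consisting of a path of length $\alpha\ge0$ from $b$ to a vertex $z$, and $D$ paths of the same length $\beta\ge1$ from $z$ to vertices of $A$, where these paths meet only in $z$ and $\alpha+\beta\le d$.
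\end{thm}
\Proof Let $M$ be large in terms of $\kappa,d,D$, and let $N>(d+1)M^d$. For some $e\le d$, the set $L_e$ of vertices of $A$ at distance $e$ from $b$ has more than $M^d$ members. For $i=e-1,\ldots,0$, let $L_i$ be a minimal set of vertices at distance $i$ from $b$ such that every vertex of $L_{i+1}$ has a neighbour in $L_i$. By minimality, each vertex of $L_i$ has a {\em private} neighbour in $L_{i+1}$, adjacent to no other vertex of $L_i$.

Since $L_0=\{b\}$, some vertex $z$ of some $L_i$ has at least $M$ neighbours in $L_{i+1}$. From each of them, follow private neighbours to $L_e$. This gives $M$ disjoint paths, and every edge between two of them lies within one set $L_j$. By Ramsey's theorem and the bound on $\omega(B)$, some $D$ of the paths are pairwise anticomplete. Add a shortest path from $b$ to $z$.~\bbox

From now on, $N$ is the number given by \ref{star} with $d=300$ and $D=h$. Let $T^q$ be the rooted tree obtained from the complete $h$-ary tree of height $h$ by replacing each edge with a path of length $q$.

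A {\em rooted graph} is a connected graph with one vertex designated as its root. A copy $\Gamma$ of a rooted graph, with root $p$, {\em hangs from} a set $B$ if $p\in B$ and $V(\Gamma)\setminus\{p\}$ is anticomplete to $B\setminus\{p\}$. If also the root of $\Gamma$ belongs to $B'\subseteq V(\Gamma)$, and a copy $\Gamma'$ within $\Gamma$ hangs from $B'$, then $\Gamma'$ hangs from $B\cup B'$.

A rooted graph $\Gamma$ {\em feeds} a rooted graph $\Gamma'$ if there is a set $B\subseteq V(\Gamma)$ such that
\begin{itemize}
\item $B$ contains the root of $\Gamma$, and every vertex of $B$ has $\Gamma[B]$-distance at most $300$ from it; and
\item $\Gamma$ contains $N$ pairwise anticomplete copies of $\Gamma'$ that hang from $B$.
\end{itemize}
A {\em tower} is a sequence $\G_0,\ldots,\G_\nu$ of finite sets of rooted graphs such that, whenever $j<i$, some member of $\G_j$ is fed by all members of $\G_i$.

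\begin{thm}\label{tower}
There exists $\nu$ such that, if $\G_0,\ldots,\G_\nu$ is a tower and $\Gamma\in\G_\nu$ satisfies $\omega(\Gamma)\le\kappa$, then for some $q\le300$, $\Gamma$ contains a copy of $T^q$ hanging from a connected set that contains the root of $\Gamma$.
\end{thm}
\Proof For $j<i$, let $\Gamma_{ij}\in\G_j$ be fed by all members of $\G_i$. If $l<j<i<\nu$, then $\Gamma$ feeds $\Gamma_{\nu i}$, which feeds $\Gamma_{ij}$, which feeds $\Gamma_{jl}$. In particular $\omega(\Gamma_{ij})\le\kappa$. Apply \ref{star} to the set $B$ through which $\Gamma_{ij}$ feeds $\Gamma_{jl}$, with $b$ the root of $\Gamma_{ij}$ and $A$ the set of roots of the $N$ copies. Colour the triple $\{i,j,l\}$ with the resulting pair $(\alpha,\beta)$.

If $\nu$ is large enough, Ramsey's theorem gives $\nu>i_0>\cdots>i_{h+2}$ such that all triples of these indices have the same colour $(\alpha,\beta)$. Write $\Delta_a=\Gamma_{i_ai_{a+1}}$. For $a\le h$, we have chosen a subtree of $\Delta_a$ with $h$ pairwise anticomplete copies of $\Delta_{a+1}$ hanging at its ends. Take this subtree in $\Delta_0$, then in each of the $h$ copies of $\Delta_1$, and so on, except that in the copies of $\Delta_h$ we take only the initial path of length $\alpha$. The union is an induced tree, consisting of a path from the root of $\Delta_0$ followed by $T^{\alpha+\beta}$. Since $\Gamma$ feeds $\Gamma_{\nu i_0}$, which feeds $\Delta_0$, the result follows.~\bbox

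We fix $\nu\ge1$ as in \ref{tower}.

\section{Gradings}

Let $r=25$. A {\em grading} of a set $Z$ is an integer-valued function $g$ on $Z$ such that each set $g^{-1}(i)$ lies within a ball of $G$ of radius $r$. (Similar orderings are used in~\cite{distant} and elsewhere in that series.) We say $u$ is {\em earlier} than $v$, and $v$ is {\em later} than $u$, if $g(u)<g(v)$. For $v\in W\subseteq Z$, let $g_W^a(v)$ be the minimum of $g$ on $N_W^a[v]$.

\beg{thm}\label{descent}
If $g$ is a grading of $Z$ and $0\le a\le\rho-r$, then the vertices $v\in Z$ with $g_Z^{a+1}(v)=g_Z^a(v)$ form a small set.
\end{thm}
\Proof If $u,v$ are adjacent vertices of this set, then $g_Z^a(u)\ge g_Z^{a+1}(v)=g_Z^a(v)$, and by symmetry equality holds. So $g_Z^a$ is constant on each component of the set, and each component lies within a ball of radius $a+r$.~\bbox

A finite set $\G$ of rooted graphs {\em leads} in a large set $Z$ if, for every large $W\subseteq Z$ and every grading of $W$, some member of $\G$ has a copy in $G[W]$ whose root is earlier than all its other vertices. The set consisting of the one-vertex graph leads in every large set. The point of the next result is that the radius $r$ does not depend on the rooted graphs involved.

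\begin{thm}\label{ball}
Let $W\subseteq Z$ be large, let $\G_0,\ldots,\G_{i-1}$ lead in $W$, where $i\ge1$, and let $M\ge1$. Then there exists $y\in Z$ such that, for each $j<i$, some member of $\G_j$ has $M$ copies in $G[W]$ that are pairwise at $G[Z]$-distance at least $9$, each meeting $N_Z^r[y]$ precisely in its root.
\end{thm}
\Proof All distances are in $G[Z]$. Say that a copy in $G[W]$ is {\em attached at} $y$ if it meets $N_Z^r[y]$ precisely in its root. Suppose the result is false. Then for each $y\in Z$ there is an index $j(y)$ for which a maximal family of copies of members of $\G_{j(y)}$, attached at $y$ and pairwise at distance at least $9$, has bounded size. Let $S(y)$ be the union of their vertex sets. Then $|S(y)|\le k$ for some constant $k\ge1$, and

\claim{1}{Every copy of a member of $\G_{j(y)}$ attached at $y$ has a vertex within distance $8$ of $S(y)$.}
Let $A_0=Z$. Given $A_{t-1}$, if some $y_t\in Z$ has more than $k$ members of $A_{t-1}$ within distance $17$, define
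$$A_t=\bigl(A_{t-1}\setminus N_Z^{17}[y_t]\bigr)\cup S(y_t).$$
Since $|A_t|<|A_{t-1}|$, the process stops, at a set $A$ say. We can colour $A$ greedily with $k$ colours so that vertices of the same colour are at distance at least $18$. The balls of radius $8$ around the vertices of one colour are pairwise anticomplete. Hence the vertices within distance $8$ of $A$ form a small set. Let $W'$ be the large set obtained by deleting them from $W$.

Each $v\in W'$ lies in $A_0\setminus A$, and so is within distance $r$ of some $y_t$. Let $t(v)$ be the greatest such $t$. Then $v\mapsto -t(v)$ is a grading of $W'$. Choose $j$ such that the vertices $v\in W'$ with $j(y_{t(v)})=j$ form a large set. Since $\G_j$ leads in $W$, this set includes a copy $\Gamma$ of a member of $\G_j$, with root $p$ say, such that $t(v)<t(p)$ for all its other vertices $v$. Thus $\Gamma$ is attached at $y_{t(p)}$.

By (1), some vertex $v$ of $\Gamma$ is within distance $8$ of some $a\in S(y_{t(p)})\subseteq A_{t(p)}$. Since $v\in W'$, we have $a\notin A$. Consequently $a\in N_Z^{17}[y_t]$ for some $t>t(p)$. But then $v$ is within distance $25=r$ of $y_t$, so $t(v)>t(p)$, a contradiction. This proves \ref{ball}.~\bbox

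\section{Trees with paths of equal length}

In this section we prove:

\begin{thm}\label{gettree}
Let $C$ be connected, let $x\in C$, and let $Z\subseteq C$ be large. Then for some $q\le300$, $G[Z]$ contains a copy of $T^q$ hanging from a connected subset of $C$ that contains $x$.
\end{thm}

Fix $C$ and $x$. Call $Z\subseteq C$ {\em good} if there is a tower $\G_0,\ldots,\G_\nu$ such that $G[Z]$ contains a copy of a member of $\G_\nu$, hanging from a connected subset of $C$ that contains $x$. By \ref{tower}, we must show that all large subsets of $C$ are good. There are three ways to build the tower, depending on how distances change when we pass to large subsets. Let $s=152$, and let $Z$ be large.
\begin{itemize}
\item $Z$ is {\em spreading} if, for every $k$ and every large $W\subseteq Z$, there exists $v\in W$ such that $N_W^5[v]$ is not covered by $k$ balls of $G[Z]$ of radius $4$.
\item A grading $g$ of $Z$ is {\em steep} if every large $W\subseteq Z$ has a vertex $v$ with $g_W^{s+1}(v)<g_Z^s(v)$.
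\end{itemize}
Large subsets of a spreading set are spreading.

\begin{thm}\label{spreading}
Every spreading subset $Z$ of $C$ is good.
\end{thm}
\Proof Take $Z_1,u,P$ as in \ref{basic}, and write $d$ for distance in $G[Z_1]$. For a rooted graph $\Gamma$, say $z\in Z_1$ is a {\em $(\Gamma,k)$-centre} if, for every $S\subseteq Z_1$ with $|S|\le k$, there are $k$ pairwise anticomplete copies of $\Gamma$ in $G[Z_1]$, in each of which
\begin{itemize}
\item the root is adjacent to $z$, and every other vertex has distance at least two from $z$; and
\item every vertex $w$ satisfies $d(w,S)\ge\min(d(w,z),3)$.
\end{itemize}
Such copies are disjoint from $S$, and only their roots can have neighbours in $S$. Say $\Gamma$ is {\em abundant} in a large set $A\subseteq Z_1$ if every large subset of $A$ has a $(\Gamma,k)$-centre for every $k$.

\claim{1}{If $\Gamma_0,\ldots,\Gamma_{i-1}$ are abundant in $A$, where $i\ge0$, then some rooted graph that feeds all of them is abundant in a large subset of $A$.}
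Let $m=5+N\sum_j|V(\Gamma_j)|$, and let $\G$ be the finite set of rooted graphs with at most $m$ vertices that feed every $\Gamma_j$. Every $(\Gamma,k+1)$-centre is a $(\Gamma,k)$-centre. So by \ref{stable} it is enough to show that, for each $k$, every large $A'\subseteq A$ has a $(\Gamma,k)$-centre for some $\Gamma\in\G$.

Let $k_1=k(|\G|+1)$, choose $M$ such that every $M$ vertices of $G$ include a stable set of size $k_1$, and let $k_2=k_1+1+mM$. The set $W$ of vertices of $A'$ that are $(\Gamma_j,k_2)$-centres for all $j$ is large. Choose $v\in W$ such that $N_W^5[v]$ is not covered by $k_2$ balls of $G[Z_1]$ of radius $4$. Linearly order the neighbours of $v$ in $Z_1$. When $d(v,c)=5$, let $a(c)$ be the first of them at distance $4$ from $c$.

Given $S\subseteq Z_1$ with $|S|\le k_1$, we construct $M$ rooted induced subgraphs, called {\em limbs}, one at a time. Let $S'$ consist of $S$, the vertex $v$, and the vertices of the previous limbs. Some $c\in N_W^5[v]$ satisfies $d(c,S')\ge5$; choose one with $a(c)$ as late as possible in the order. Let $Q$ be a path of $G[Z_1]$ of length $4$ from $a(c)$ to $c$. For each $j$, use that $c$ is a $(\Gamma_j,k_2)$-centre, with the set $S'\cup V(Q)$, to choose $N$ copies of $\Gamma_j$. The new limb is induced on the vertices of $Q$ and of all these copies, and its root is $a(c)$. It feeds $\Gamma_j$, through the set consisting of $V(Q)$ and the roots of the copies of $\Gamma_j$. So it is a copy of a member of $\G$.

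Since $d(c,S')=d(c,v)=5$, each $w\in V(Q)$ satisfies $d(w,S')\ge d(w,v)$. Each other vertex $w$ of the limb satisfies $d(w,S')\ge3$: this follows from the second bullet if $d(w,c)\ge3$, and from the triangle inequality otherwise. Hence the limb satisfies both bullets for $v$ and $S$. Moreover it is disjoint from the previous limbs, and only its root can have a neighbour in them.

Now let $a'$ be the root of a subsequent limb. It is different from $a(c)$, and so it precedes $a(c)$ by the choice of $c$. Thus $d(a',c)\ge5$, and $a'$ has no neighbour in $V(Q)\setminus\{a(c)\}$. It also has no neighbour in the chosen copies, since they are at distance at least three from $v$. So all edges between limbs join their roots, and some $k_1$ limbs are pairwise anticomplete.

If $v$ is not a $(\Gamma,k)$-centre for any $\Gamma\in\G$, let $S$ be the union of sets witnessing this. Then $k$ of the $k_1$ limbs just found are copies of the same member of $\G$, a contradiction. This proves (1).

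\bigskip

Applying (1) repeatedly gives a tower $\{\Gamma_0\},\ldots,\{\Gamma_\nu\}$ and a $(\Gamma_\nu,k)$-centre $z$, where $k=|V(\Gamma_\nu)|+2$. Let $Q$ be a shortest path of $G[Z_1]$ from $u$ to $z$, and let $S$ be the set of its vertices at distance less than $k$ from $z$. Take a copy of $\Gamma_\nu$ as in the definition of a centre. It lies within distance $k-2$ of $z$, and so is anticomplete to $V(Q)\setminus S$. In particular it does not contain $u$. Hence it hangs from the set consisting of $V(P)\cup V(Q)$ and its own root. This proves \ref{spreading}.~\bbox

\begin{thm}\label{steep}
If a large set $Z\subseteq C$ has a steep grading $g$ and has no spreading subset, then $Z$ is good.
\end{thm}
\Proof We first use the absence of spreading subsets.

\claim{1}{For every large $A\subseteq Z$ and every $\lambda$, there is a large $A'\subseteq A$ with the following property. For every large $W\subseteq A'$ and every $M$, some ball $N_A^r[y]$ contains $M$ vertices of $W$ that are pairwise at $G[A']$-distance more than $\lambda$.}
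We claim that there are a large $A_\lambda\subseteq A$ and a constant $k$ such that every ball of $G[A_\lambda]$ of radius $\lambda$ is covered by $k$ balls of $G[A]$ of radius $4$. This is trivial for $\lambda\le4$. Suppose it holds for some $\lambda\ge4$. Since $A_\lambda$ is not spreading, there are $k'$ and a large $A_{\lambda+1}\subseteq A_\lambda$ whose balls of radius $5$ are each covered by $k'$ balls of $G[A_\lambda]$ of radius $4$. Its balls of radius $\lambda+1$ are therefore each covered by $k'$ balls of $G[A_\lambda]$ of radius $\lambda$, and the claim follows by induction.

Let $A'=A_\lambda$. By \ref{ball}, applied to the one-vertex graph, some ball $N_A^r[y]$ contains $kM$ vertices of $W$ pairwise at $G[A]$-distance at least $9$. Each ball of $G[A']$ of radius $\lambda$ contains at most $k$ of them, so we can choose $M$ of them greedily. This proves (1).

\bigskip

Let $t=2r+1$, so that $s=2t+2r$. For a rooted graph $\Gamma$ and $A\subseteq Z$, say $u\in A$ is a {\em $\Gamma$-tip of $A$} if there is a copy of $\Gamma$ in $G[A]$ such that
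\begin{itemize}
\item its root is joined to $u$ by a path of $G[A]$ of length at most $t$, called its {\em tail}; and
\item every vertex within $G[Z]$-distance $t$ of a nonroot vertex of the copy is later than $u$.
\end{itemize}
In particular, its nonroot vertices have $G[Z]$-distance more than $t$ from $u$. Consequently:

\claim{2}{The copy hangs from the union of its tail and $N_Z^{2r}[u]$.}
In this proof, say $\Gamma$ is {\em abundant} in a large set if every large subset of it has a $\Gamma$-tip. The one-vertex graph is abundant in $Z$.

\claim{3}{If $\Gamma_0,\ldots,\Gamma_{i-1}$ are abundant in a large set $Z'\subseteq Z$, then some rooted graph that feeds all of them is abundant in a large subset of $Z'$.}
Let $A\subseteq Z'$ be large. By \ref{stable}, it is enough to find a $\Gamma$-tip of $A$ for some $\Gamma$ that feeds every $\Gamma_j$ and has size bounded independently of $A$. Take $A'$ as in (1), with $\lambda=2(s+t+\sum_j|V(\Gamma_j)|)$. Let $W$ be the set of vertices $v\in A'$ that are $\Gamma_j$-tips of $A'$ for all $j$ and satisfy $g_{A'}^{s+1}(v)<g_Z^s(v)$. Each of these conditions fails only on a small set, so $W$ is large. By (1) there are $y\in A$ and $v,u_1,\ldots,u_N\in W\cap N_A^r[y]$, pairwise at $G[A']$-distance more than $\lambda$. Let $R$ be the union of the vertex sets of shortest paths of $G[A]$ from $y$ to these vertices.

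There is a path $v_0,\ldots,v_{s+1}$ of $G[A']$, with $v_0=v$, whose last vertex is earlier than every vertex of $N_Z^s[v]$. For each $u_a$ and each $j$, choose a copy of $\Gamma_j$ and its tail in $G[A']$, witnessing that $u_a$ is a tip. Let $\Gamma$ be the subgraph induced on $\{v_0,\ldots,v_{s+1-t}\}\cup R$ together with all these copies and tails, rooted at $v_{s+1-t}$. Its size is bounded.

For each $j$, let $B_j$ consist of $\{v_0,\ldots,v_{s+1-t}\}\cup R$ and the tails of the $N$ copies of $\Gamma_j$. By the choice of $\lambda$, each of these copies is anticomplete to the other copies, to their tails, and to $\{v_0,\ldots,v_{s+1}\}$. Also $R\subseteq N_Z^{2r}[u_a]$ for each $a$. By (2), the copies hang from $B_j$. Every vertex of $B_j$ has $G[B_j]$-distance at most $s+1+2r\le300$ from the root of $\Gamma$. Hence $\Gamma$ feeds $\Gamma_j$.

Finally, $v_{s+1}$ is a $\Gamma$-tip of $A$. Indeed, let $w$ be a nonroot vertex of $\Gamma$. If $w$ is a nonroot vertex of a copy chosen for $u_a$, then every vertex of $N_Z^t[w]$ is later than $u_a$, and $u_a$ is later than $v_{s+1}$. Otherwise $w$ has $G[Z]$-distance at most $2r+t=s-t$ from $v$, and so $N_Z^t[w]\subseteq N_Z^s[v]$. This proves (3).

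\bigskip

By (3) there is a tower $\{\Gamma_0\},\ldots,\{\Gamma_\nu\}$ with $\Gamma_\nu$ abundant in some large $A\subseteq Z$. Let $\mu=t+|V(\Gamma_\nu)|$, and take $A'$ as in (1) with $\lambda=2\mu$. Take $Z_1\subseteq A'$ and $u,P$ as in \ref{basic}. By (1), there are two $\Gamma_\nu$-tips $v,v'$ of $Z_1$ whose $G[Z]$-distance is at most $2r$ and whose $G[Z_1]$-distance is more than $2\mu$.

Let $Q$ be a shortest path of $G[Z_1]$ from $u$ to $\{v,v'\}$, ending at $v$ say. No vertex of $Q$ is within $G[Z_1]$-distance $\mu$ of $v'$, for it would then be within the same distance of $v$. So the copy of $\Gamma_\nu$ belonging to $v'$ is anticomplete to $Q$, and hence to $P$. By (2), it hangs from the connected set formed by $P$, $Q$, $N_Z^{2r}[v']$ and its tail. This proves \ref{steep}.~\bbox

\begin{thm}\label{flat}
If $Z\subseteq C$ is large and no large subset of $Z$ has a steep grading, then $Z$ is good.
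\end{thm}
\Proof The hypothesis can be iterated, as follows.

\claim{1}{For every large $A\subseteq Z$, every grading $g$ of $A$ and every $\lambda$, there is a large $W\subseteq A$ such that $g_W^\lambda(v)\ge g_A^s(v)$ for all $v\in W$.}
This is trivial for $\lambda\le s$. Suppose $W$ works for some $\lambda\ge s$. The restriction of $g$ to $W$ is not steep, so there is a large $W'\subseteq W$ on which $g_{W'}^{s+1}\ge g_W^s$. For $v\in W'$, taking minima over $N_{W'}^{\lambda-s}[v]$ gives $g_{W'}^{\lambda+1}(v)\ge g_W^\lambda(v)\ge g_A^s(v)$. This proves (1).

\claim{2}{Suppose that $\G_0,\ldots,\G_{i-1}$ lead in a large set $Z'\subseteq Z$, where $i\ge1$. Then there are $\Gamma_j\in\G_j$ for $j<i$, and a finite set of rooted graphs, each feeding every $\Gamma_j$, that leads in a large subset of $Z'$.}
Let $\lambda$ bound the number of vertices in the members of all the sets $\G_j$. For each sequence $\sigma=(\Gamma_0,\ldots,\Gamma_{i-1})$ with $\Gamma_j\in\G_j$, let $\G_\sigma$ be the set of rooted graphs with at most $300+iN(\lambda+r)$ vertices that feed all terms of $\sigma$. Suppose that no $\G_\sigma$ leads in a large subset of $Z'$. By passing to a large subset once for each $\sigma$, we obtain a large $A\subseteq Z'$ and, for each $\sigma$, a grading $g_\sigma$ of $A$ under which no copy in $G[A]$ of a member of $\G_\sigma$ has its root earlier than all its other vertices.

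Let $a=s+2r$. By (1) and \ref{descent}, there is a large $W\subseteq A$ such that, for each of these finitely many gradings $g$ and all $v\in W$,
$$g_W^\lambda(v)\ge g_A^s(v)\qquad\mbox{and}\qquad g_A^{a+1}(v)<g_A^a(v).$$
Apply \ref{ball} to $W\subseteq A$ with $M=N+300$. We obtain $y\in A$, a sequence $\sigma=(\Gamma_0,\ldots,\Gamma_{i-1})$, and $M$ copies of each $\Gamma_j$. Let $g=g_\sigma$ and $\gamma=g_A^{s+r}(y)$.

If $p$ is the root of one of these copies, then each vertex $w$ of that copy satisfies
$$g(w)\ge g_W^\lambda(p)\ge g_A^s(p)\ge\gamma.$$
On the other hand, $g_A^{a+1}(p)<g_A^a(p)\le\gamma$. Let $Q$ be a shortest path of $G[A]$ from $y$ to a vertex $z$ with $g(z)<\gamma$. It follows that $Q$ has length at most $r+a+1=228$.

Each vertex of $Q$ belongs to or has a neighbour in at most one of the $M$ copies of $\Gamma_j$. For each $j$, keep $N$ copies that are anticomplete to $Q$, and let $B_j$ consist of $V(Q)$ and the vertices of shortest paths of $G[A]$ from $y$ to their roots. The nonroot vertices of these copies lie outside $N_A^r[y]$, and the copies are pairwise anticomplete, so they hang from $B_j$. Every vertex of $B_j$ has $G[B_j]$-distance at most $228+r\le300$ from $z$.

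Thus the subgraph induced on all the sets $B_j$ and all the copies kept, rooted at $z$, is a copy of a member of $\G_\sigma$. But $z$ is its only vertex at which $g$ is less than $\gamma$, contrary to the choice of $g_\sigma$. This proves (2).

\bigskip

Starting with the one-vertex graph, (2) gives a tower $\G_0,\ldots,\G_\nu$ such that $\G_\nu$ leads in a large $Z'\subseteq Z$. By \ref{basic} there is a large $W\subseteq Z'$ whose vertices all have the same $G[C]$-distance $e$ from $x$. Number the vertices at $G[C]$-distance $e-1$ from $x$, and grade each vertex of $W$ by the least number of one of its neighbours. Take a copy in $G[W]$ of a member of $\G_\nu$ whose root $p$ is earlier than its other vertices. The least-numbered neighbour of $p$ has no other neighbour in this copy. So the copy hangs from a shortest path of $G[C]$ from $x$ to $p$ through that neighbour. This proves \ref{flat}.~\bbox

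Every large subset of $C$ has a subset to which one of \ref{spreading}, \ref{steep} and \ref{flat} applies, and so is good. This proves \ref{gettree}.

\section{Banana trees}

A {\em crown} at a vertex $x$ is a tree consisting of $T^q$, for some $q\le300$, and a path from $x$ to its root, possibly of length zero. Let $S$ be a tree. A {\em crowned banana tree of shape $S$} is obtained from $S$ by replacing each edge with $h$ internally disjoint paths of length at least $h$, and then attaching a crown at each vertex of $S$. In this section we find one in $G$. The arguments are adapted from sections 2--6 of~\cite{bananas}. We cannot quote the results there, because they assume that $G$ contains no subdivision of some fixed graph.

A {\em $k$-linker of depth $d$} consists of pairwise anticomplete sets $K_1,\ldots,K_k,C$, where each $K_i$ is connected and $C$ is large, together with paths $P_i(v)$ for $v\in C$ and $1\le i\le k$, such that
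\begin{itemize}
\item $P_i(v)$ starts at $v$, has length at most $d$, and is disjoint from $K_1\cup\cdots\cup K_k$; and
\item its last vertex has a neighbour in $K_i$ and none in $K_j$ for $j\ne i$, and its other vertices have no neighbours in $K_1\cup\cdots\cup K_k$.
\end{itemize}

\begin{thm}\label{router}
Let $K_1,\ldots,K_k$ be connected and pairwise at distance at least three, and let every vertex of a large set $C$ have distance exactly $e\ge2$ from each $K_i$. Then there is a $k$-linker of depth $e-1$.
\end{thm}
\Proof Obtain $P_i(v)$ from a shortest path from $v$ to $K_i$ by deleting the last vertex.~\bbox

\begin{thm}\label{linker}
If $\rho\ge3d+3$ and there is a $k$-linker of depth $d$ for every $k$, then $G$ contains a crowned banana tree of every shape.
\end{thm}
\Proof Given $S$, let $F$ be obtained by replacing each edge of $S$ with $h$ paths of length $h$, and let $D=|E(F)|+|V(S)|$. Take a $k$-linker with $k$ large. For $v\in C$, the paths $P_i(v)$ have distinct last vertices. By \ref{star}, the subgraph induced on their union contains a subdivided star with $D$ legs, ending at the last vertices of the paths $P_i(v)$ for $i$ in some set $I(v)$. By passing to a large subset of $C$, we may assume that $I(v)=I$ for all $v$. For $i\in I$, the end of leg $i$ is the only vertex of the star with a neighbour in $K_i$.

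Next let $C'\subseteq C$ be large and connected, let $x\in C'$, and let $i\in I$. By \ref{gettree}, $G[C']$ contains a copy $T$ of some $T^q$, at $G$-distance at least $d+2$ from $x$, hanging from a path of $G[C']$ that starts at $x$. Follow this path from the root of $T$ to the first vertex $v$ at $G$-distance $d+2$ from $T$. Then $T$ hangs from the union of this subpath and $P_i(v)$. Call the union of all three an {\em $i$-piece}. It is anticomplete to $K_j$ for $j\ne i$, and $T$ is anticomplete to $K_i$.

We can find a star or an $i$-piece within distance $d$ of any given large subset of $C$, and it lies within distance $2d+2$ of a set of bounded size. Deleting the vertices within distance $3d+3$ of the latter set leaves a large set. We may therefore choose, pairwise anticomplete, one star for each vertex of $F$ and one $i$-piece for each $i\in I$.

Identify $I$ with $E(F)\cup V(S)$. For $i=ab\in E(F)$, join leg $i$ of the star of $a$ to leg $i$ of the star of $b$ by an induced path through $K_i$. For $i=a\in V(S)$, use leg $i$ of the star of $a$, the set $K_i$ and the $i$-piece to make a crown at the centre of that star. After all unused legs and pieces are discarded, we have the required induced subgraph.~\bbox

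\begin{thm}\label{nolinker}
If $\rho\ge3h+9$, then $G$ contains a crowned banana tree of every shape.
\end{thm}
\Proof Let $d=h+2$. By \ref{linker}, we may assume that for some $k$ there is no $k$-linker of depth $d$.

\claim{1}{Every large set has two large subsets at distance at least $d$.}
Suppose that $Z$ is a counterexample, and let $A\subseteq Z$ be large and connected. Order $A$ so that its initial segments are connected. Let $K$ be the shortest initial segment such that the set $A'$ of vertices of $A$ within $G$-distance $d+1$ of $K$ satisfies $\chi(A')\ge\chi(A)/2$. By minimality $\chi(A')\le\chi(A)/2+\tau$, so both $A'$ and $A\setminus A'$ are large. The vertices of $A$ within distance two of $K$ have distance at least $d$ from $A\setminus A'$, and so form a small set. Hence, for some $e\in\{3,\ldots,d+1\}$, the vertices of $A$ at distance exactly $e$ from $K$ form a large set. Repeat the argument within a large component of this set, $kd$ times in all. Some value of $e$ occurs $k$ times, and \ref{router} gives a contradiction. This proves (1).

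\bigskip

Slightly changing a term from~\cite{bananas}, a {\em pineapple in $Z$} is a pair $(Y,A)$ of subsets of $Z$ such that $Y$ is connected, $A$ is large, and every vertex of $A$ has $G[Z]$-distance exactly two from $Y$. By \ref{basic}, there is a pineapple in every large set. A {\em cover} of a large set $C$ is a function $f$ assigning to each $v\in C$ a neighbour $f(v)\notin C$. It is {\em fruitful} if in every large subset of $C$ there is a pineapple $(Y,A)$ such that $f(v)$ has a neighbour in $Y$ for all $v\in A$. The restriction of a fruitful cover to a large subset is fruitful.

\claim{2}{Every large set $Z$ has a large subset with a fruitful cover whose values lie in $Z$.}
Suppose not, and let $Z_0=Z$. For $i=1,\ldots,k$, take a pineapple $(K_i,C_i)$ in $Z_{i-1}$. For $v\in C_i$, let $f_i(v)\in Z_{i-1}$ be a neighbour of $v$ that has a neighbour in $K_i$. This cover of $C_i$ is not fruitful; let $Z_i\subseteq C_i$ be a large set witnessing that. For $i<j$, the vertices $v\in C_j$ such that $f_i(v)$ has a neighbour in $K_j$ then form a small set. Delete all these sets from $Z_k$. The remaining set, with $K_1,\ldots,K_k$ and the edges $vf_i(v)$, gives a $k$-linker of depth one. This contradiction proves (2).

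\claim{3}{If $f,f'$ are fruitful covers of $C$, then $C$ has pairwise anticomplete subsets $Y_1,\ldots,Y_h,A$, with each $Y_i$ connected and $A$ large, such that $f(v)$ and $f'(v)$ have neighbours in every $Y_i$ for all $v\in A$.}
Take a pineapple $(Y,A')$ in $C$ as in the definition for $f$, and then a pineapple $(Y',A'')$ in $A'$ as in the definition for $f'$. Some $w\in C$ has neighbours in both $Y$ and $Y'$. Let $Y_1=Y\cup Y'\cup\{w\}$, delete the neighbours of $w$ from $A''$, and repeat within what remains. This proves (3).

\claim{4}{If $S$ is a rooted tree and $f$ is a fruitful cover of $C$, then for some $v\in C$, $G[C\cup\{f(v)\}]$ contains a crowned banana tree of shape $S$ in which $f(v)$ corresponds to the root of $S$.}
We use induction on $|V(S)|$. We handle the children of the root one at a time, maintaining a large set $C'\subseteq C$, which initially is $C$. Let $S'$ be the subtree rooted at the next child. By (2), some large subset of $C'$ has a fruitful cover $f'$ with values in $C'$. Apply (3) to $f,f'$ on this subset, obtaining $Y_1,\ldots,Y_h,A$. By (1), there are large $A',A''\subseteq A$ at distance at least $d$. By induction, for some $v''\in A''$, $G[A''\cup\{f'(v'')\}]$ contains a crowned banana tree of shape $S'$ rooted at $f'(v'')$. Only its root has neighbours in the sets $Y_i$.

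For every $v\in A'$, the vertex $f(v)$ has distance at least $d-2=h$ from this banana tree, and is joined to $f'(v'')$ by an induced path through each $Y_i$. Also, $A'$ is anticomplete to the banana tree and to all the sets $Y_i$. Replace $C'$ by $A'$, and go on to the next child.

At the end, choose $v$ in a large component of $C'$, and add the $h$ paths from $f(v)$ for each child. By \ref{gettree}, $G[C'\cup\{f(v)\}]$ contains a crown at $f(v)$. Adding it proves (4).

\bigskip

The result follows from (2) and (4). This proves \ref{nolinker}.~\bbox

The bound on $\rho$ in \ref{nolinker} depends on $h$. For smaller $\rho$ we will use the following.

\begin{thm}\label{middle}
If $G[Z]$ has a large ball of radius $\rho+1$ for every large set $Z$, then $G$ contains a crowned banana tree of every shape.
\end{thm}
\Proof Let $Z_0=V(G)$. For $i\ge1$, choose $z_i\in Z_{i-1}$ such that $N_{Z_{i-1}}^{\rho+1}[z_i]$ is large, and let $Z_i$ be the set of its vertices at $G$-distance $\rho+1$ from $z_i$. This set is large. Let $K_i=N_{Z_{i-1}}^{\rho-2}[z_i]$. Every vertex of $Z_i$ has $G$-distance exactly three from $K_i$, and $K_j\subseteq Z_i$ for $j>i$. By \ref{router}, there is a $k$-linker of depth two for every $k$, and \ref{linker} applies.~\bbox

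\section{Controlled ideals}

Following~\cite{burling}, define graphs $B'_k$ with some vertices {\em marked}. The graph $B'_1$ is an edge with one end marked. To obtain $B'_{k+1}$ from $B'_k$, add for each marked vertex $a$ a new copy of $B'_k$, with its marks, and a new unmarked vertex adjacent to the neighbours of $a$ in $B'_k$ and to the marked vertices of the new copy. We need the following known result.

\begin{thm}\label{known}
{\rm \cite{burling,strings}} Let $\rho\ge2$, and let $\mathcal C$ be a $\rho$-controlled ideal with bounded clique number that is not colourable. Then either $B'_k\in\mathcal C$ for every $k$, or for every $t$, some member of $\mathcal C$ is a subdivision of $K_{t,t}$ in which each edge becomes a path of length between $2$ and $\rho+3$.
\end{thm}

This combines three statements from section 2 of~\cite{burling}. If the second outcome fails for some $t$, then $\mathcal C$ is $2$-controlled, by a theorem of~\cite{strings}. It also excludes the $1$-subdivision of $K_{t,t}$, so by the main theorem of~\cite{burling} it includes all the graphs of Burling's construction. Each $B'_k$ is an induced subgraph of one of these.

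The next fact is essentially known (compare~\cite{strings}), and we give a proof for completeness.

\begin{thm}\label{inburling}
Let $H$ be obtained from a tree by adding parallel edges, and let $J$ be a subdivision of $H$ in which each edge becomes a path of length at least two. Then some $B'_k$ contains $J$.
\end{thm}
\Proof Call a marked graph {\em realizable} if some $B'_k$ has a copy of it with the same marks. From the construction, the disjoint union of two realizable graphs $F,F'$ is realizable. It remains so if we choose a marked vertex of $F$, join it to all marked vertices of $F'$, and unmark it. In particular we may unmark a vertex, and we may unmark a vertex while attaching a marked leaf to it.

We show by induction on $|V(H)|$ that for $v\in V(H)$, the graph $J\setminus v$ is realizable when precisely the neighbours of $v$ are marked. Each component of $J\setminus v$ consists of a smaller graph $J'$ of the same kind as $J$, together with some number $t$ of paths of positive length, attached at a neighbour $u$ of $v$ in $H$ and marked at their other ends. Start with $J'\setminus u$, with the neighbours of $u$ marked, and add $t$ isolated marked vertices. Add $u$, adjacent to all the marked vertices. Then unmark the vertices of $J'$, and extend the $t$ paths to their proper lengths. This completes the induction, and adding $v$ gives $J$.~\bbox

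\noindent{\bf Proof of \ref{main}.}\ \ Call a subdivision of $J$ {\em admissible} if only edges with an end in the core are subdivided. Let $\mathcal C$ be the ideal of graphs with clique number at most $\kappa$ that contain no admissible subdivision, and suppose that it is not colourable.

\claim{1}{$\mathcal C$ is not $300$-controlled.}
Otherwise, by \ref{known}, \ref{inburling} and the bipartite Ramsey theorem, for each $t$ some member of $\mathcal C$ is obtained from $K_{t,t}$ by replacing all edges with paths of the same length $q$, where $2\le q\le303$. Now $2q$ divides $\ell$. So $J$ is obtained from a simple bipartite graph by replacing all edges with paths of length $q$. For large $t$, this member of $\mathcal C$ therefore contains $J$, a contradiction. This proves (1).

\bigskip

Let $h=|V(J)|+1$, and let $S$ be the tree underlying $H$.

\claim{2}{Every crowned banana tree of shape $S$ contains an admissible subdivision of $J$.}
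Every positive integer $q\le300$ divides $\ell$. So if $J$ is a tree, each $T^q$ contains $J$. Otherwise, for each edge of $H$ whose path lies in the core of $J$, keep one of the corresponding $h$ paths. This gives a subdivision of the core.

Now let $ab$ be an edge of $H$ with $a$ in the core and $b$ outside it. Let $J_b$ be the subtree of $J$ induced on $a$ and the component of $J\setminus a$ containing $b$. Each $T^q$ contains a copy of $J_b$ with $a$ at the root. Keep one path from $a$ to $b$, the initial path of the crown at $b$, and such a copy of $J_b$ in that crown. Together these form a subdivision of $J_b$ in which only the edge incident with $a$ is subdivided. Doing this for all such edges $ab$ proves (2).

\bigskip

Let $R=\max(300,3h+9)$. Choose $\rho\le R$ maximum such that $\mathcal C$ has a $\rho$-bounded subideal that is not colourable. By (1), $\rho\ge300$. Choose $G_1,G_2,\ldots$ from this subideal as in section 2. If $\rho=R$, then \ref{nolinker} applies to their ultraproduct. If $\rho<R$, then $\mathcal C$ is $(\rho+1)$-controlled, and so \ref{middle} applies. In either case, almost every $G_n$ contains a crowned banana tree of shape $S$. By (2), this contradicts $G_n\in\mathcal C$, and so proves \ref{main}.~\bbox

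\end{document}
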